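# Sharp global rigidity for the Yamabe problem on products of Einstein manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We upgrade the local rigidity theorem of de Lima, Piccione and Zedda to global uniqueness for products of two positive Einstein manifolds. Uniqueness holds on an explicit closed interval of product metrics, and this interval is optimal for spheres. The result covers all factors of equal dimension and all but finitely many other pairs of dimensions. It answers the question of de Lima, Piccione and Zedda on $S^n\times S^n$ for every $n\ge2$, proves a conjecture of Petean, and shows that the Yamabe invariant of $S^2\times S^2$ is at least $12\sqrt2\,\pi$.

## 1. Known results and new results

Let $(M_0^k,g_0)$ and $(M_1^l,g_1)$ be closed connected manifolds of constant positive scalar curvature. Put $M=M_0\times M_1$, $m=k+l$ and $g_\lambda=g_0\oplus\lambda g_1$.

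Under a spectral nondegeneracy condition, the main theorem of de Lima, Piccione and Zedda [LPZ] gives a discrete set of instants $\lambda$. Outside this set the family $g_\lambda$ is *locally* rigid among constant scalar curvature metrics. At all but finitely many instants of the set it bifurcates. Otoba and Petean [OP] extended the bifurcation results to harmonic Riemannian submersions.

Local rigidity does not exclude solutions far from $g_\lambda$. For Einstein factors, the best global results known to me are the following.

- Uniqueness in the conformal class holds at the single value of $\lambda$ for which $g_\lambda$ is Einstein (Obata [O]).
- In an unspecified neighbourhood of that value, $g_\lambda$ is a Yamabe minimizer (Böhm, Wang and Ziller [BWZ]) and uniqueness holds [LPZ, §4.2].
- On the interval $I$ below, there are no nonconstant solutions that depend on only one factor (Bidaut-Véron and Véron [BV]).

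For $S^n\times S^n$, [LPZ, §4.2] proves local rigidity for $\frac{n-1}n<\lambda<\frac n{n-1}$ and asks whether uniqueness holds on this whole interval. For $n=2$, Petean [P] conjectured uniqueness on the closed interval; see also LeBrun [L2].

**Theorem 1.** There is an absolute constant $m_*$ with the following property. Let $k,l\ge2$, with $k=l$ or $k+l\ge m_*$. Suppose $\mathrm{Ric}_{g_0}=(k-1)g_0$ and $\mathrm{Ric}_{g_1}=(l-1)g_1$. If
$$\lambda\in I:=\Big[\frac{l-1}{k},\ \frac{l}{k-1}\Big],$$
then every constant scalar curvature metric conformal to $g_\lambda$ is a constant multiple of $g_\lambda$.

Any two positive Einstein metrics can be scaled to have these Einstein constants.

**Corollary 2.** Under these hypotheses, $g_\lambda$ is a Yamabe minimizer for every $\lambda\in I$. For round spheres the following are equivalent:

1. $\lambda\in I$;
2. $g_\lambda$ is, up to scale, the only constant scalar curvature metric in its conformal class;
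3. $g_\lambda$ is a Yamabe minimizer.

In particular, for all $n\geq 2$ the Yamabe invariant satisfies
$$\mathcal Y(S^n\times S^n)\ge(2n-1)\sqrt{n(n-1)}\;\mathrm{Vol}(S^n)^{2/n}.$$

Thus $\mathcal Y(S^2\times S^2)\ge12\sqrt2\,\pi$, which is the Yamabe invariant of $\mathbb{CP}^2$ [L1]. The best earlier bound known to me is $\mathcal Y(S^2\times S^2)>16\pi$, which follows from [BWZ].

I do not compute $m_*$, and the finitely many pairs with $k\ne l$ and $k+l<m_*$ are not settled here.

Theorem 1 follows from a new inequality, valid for *all* positive functions. Let $\Pi_i$ be the projection onto $TM_i$, let $D=\frac lm\Pi_0-\frac km\Pi_1$, and let $\mathring\nabla^2$ denote the trace-free Hessian.

**Theorem 3.** Let $k,l\geq2$, with $k=l$ or $k+l\ge m_*$. Let $M$ carry a product metric with $\mathrm{Ric}\ge l$ on $TM_0$ and $\mathrm{Ric}\ge l-1$ on $TM_1$. Then every smooth $v>0$ satisfies
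$$\mathcal I(v):=\int_M v^{1-m}\Big(|\mathring\nabla^2v|^2+D(\nabla v,\nabla v)\Big)\ge0,$$
with equality only for constant $v$.

The proof adds a divergence that makes the integrand nonnegative. This strategy goes back to [O], [GS] and [BV]. The new ingredient is the vector field of Lemma 4. It is built from a parallel Weyl-type tensor and is damped where $|\nabla\log v|$ is large, yet its divergence does not involve $\Delta v$.

## 2. Theorem 3 implies Theorem 1 and Corollary 2

Write $\mathrm{Ric}_{g_\lambda}=r_0\Pi_0+r_1\Pi_1$. The condition $\lambda\in I$ means $\frac{l-1}l\le\frac{r_1}{r_0}\le\frac k{k-1}$. After exchanging the factors if necessary and rescaling, we obtain a metric $g$ with $r_0=l$ and $r_1=l-\vartheta$, where $0\le\vartheta\le1$. Its trace-free Ricci tensor is $\vartheta D$.

Suppose $v^{-2}g$ has constant scalar curvature. Its trace-free Ricci tensor is $\hat E=\vartheta D+(m-2)v^{-1}\mathring\nabla^2v$. The contracted Bianchi identity gives $\operatorname{div}_g(v^{2-m}\hat E)=0$, so $\int v^{2-m}\langle\hat E,\nabla^2v\rangle=0$. Since $D$ is parallel and trace-free,
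$$\int v^{2-m}\langle D,\mathring\nabla^2v\rangle=(m-2)\int v^{1-m}D(\nabla v,\nabla v).\tag{1}$$
Together these give Obata's identity in the form
$$(1-\vartheta)\int v^{1-m}|\mathring\nabla^2v|^2+\vartheta\,\mathcal I(v)=0.$$
If $\vartheta>0$, then $\mathcal I(v)\le0$. If $\vartheta=0$, then $\mathring\nabla^2v=0$, and (1) gives $\mathcal I(v)=0$. In both cases Theorem 3 shows that $v$ is constant. This proves Theorem 1.

Every conformal class contains a Yamabe minimizer, and it has constant scalar curvature [LP]. Hence uniqueness implies minimality. For round spheres and $\lambda\notin I$,
$$\lambda_1(g_\lambda)=\min(k,l/\lambda)<\frac{k(k-1)+l(l-1)/\lambda}{m-1}.$$
The second variation of the Yamabe functional then has a negative direction, so $g_\lambda$ is not a minimizer. Evaluating the functional at $\lambda=n/(n-1)$ gives the stated bound. ∎

## 3. Divergence identities

Set $\nu=m-1$ and $\epsilon=1/(m-2)$. Write
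$$p=\nabla\log v=p_0+p_1,\quad X=|p_0|^2,\quad Y=|p_1|^2,\quad \rho=X+Y,\quad \xi=X/\rho,\quad\eta=Y/\rho .$$
Where $p\neq0$, choose unit vectors $e_i\in TM_i$ such that $e:=p/|p|=\sqrt\xi\,e_0+\sqrt\eta\,e_1$. Decompose
$$K:=\frac{\nabla^2v}{v}=S+\sigma\,\mathrm{Id}=\begin{pmatrix}A\,\mathrm{Id}+T_0&N\\ N^t&B\,\mathrm{Id}+T_1\end{pmatrix},$$
with $S,T_0,T_1$ trace-free. Then
$$|S|^2=\tfrac{kl}m(A-B)^2+|T_0|^2+|T_1|^2+2|N|^2.$$

Put $\operatorname{Div}\mathcal V=v^{m-3}\operatorname{div}(v^{3-m}\mathcal V)$. For every smooth vector field $\mathcal V$,
$$\mathcal I(v)=\int v^{3-m}F,\qquad F:=|S|^2+D(p,p)+\operatorname{Div}\mathcal V .$$
For our fields, $F$ is at each point a continuous function of $(p,K)$. **It therefore suffices to choose $\mathcal V$ so that $F>0$ for all $K$ and all $p\ne0$.**

Let $\partial$ denote differentiation in $p$ with $K$ fixed. Suppose $\mathcal V(p,K)$ is built from parallel tensors and is homogeneous of degree $d\in\{0,1\}$ in $K$. Since $\nabla p=K-p\otimes p$,
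$$\operatorname{Div}\mathcal V=K_{ia}\partial_a\mathcal V^i-(m-4+d+p\cdot\partial)\langle p,\mathcal V\rangle+\frac{\partial\mathcal V^i}{\partial K_{jb}}\,\frac{\nabla_i\nabla_j\nabla_bv}{v}.\tag{2}$$

### First-order fields

For functions $f_i(X,Y)$, formula (2) gives
$$\begin{aligned}\operatorname{Div}(f_0p_0-f_1p_1)={}&(kf_0+2Xf_{0,X})A-(lf_1+2Yf_{1,Y})B\\&+2f_{0,X}T_0(p,p)-2f_{1,Y}T_1(p,p)+2(f_{0,Y}-f_{1,X})\langle Np_1,p_0\rangle\\&-X(m-2+p\cdot\partial)f_0+Y(m-2+p\cdot\partial)f_1 .\end{aligned}\tag{3}$$
For a function $h(X,Y)$, define
$$Z_h=\tfrac1m\big[(lh+2Yh_Y)p_0-(kh+2Xh_X)p_1\big].$$
For this field the first line of (3) equals $\frac1m(A-B)(k+2X\partial_X)(l+2Y\partial_Y)h$. So $\operatorname{Div}Z_h$ does not involve $\sigma$.

### A Weyl-type field

Let $K^{\rm off}$ be the off-diagonal part of $K$, and define
$$W_0K=T_0-(k-1)A\Pi_0,\quad W_1K=T_1-(l-1)B\Pi_1,\quad W_2K=K^{\rm off}-lB\Pi_0-kA\Pi_1 .$$
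Each operator has the form $K_{jb}\mapsto C_{ijab}K_{jb}$ for a parallel algebraic curvature tensor $C$, namely a multiple of a Kulkarni–Nomizu product of the $\Pi_i$. Commuting derivatives gives
$$\operatorname{div}(W_i\nabla^2v)=\mathrm{Ric}(\Pi_i\nabla v)\quad(i=0,1),\qquad\operatorname{div}(W_2\nabla^2v)=0.\tag{4}$$
Let $W=\frac1m\big(\frac l{k-1}W_0+\frac k{l-1}W_1-W_2\big)$. Explicitly,
$$WK=-(A-B)D+\tfrac{l}{m(k-1)}T_0+\tfrac{k}{m(l-1)}T_1-\tfrac1mK^{\rm off}.$$
This operator is self-adjoint, has norm $1$, and annihilates $\mathrm{Id}$.

Put $\Omega=W(p\otimes p)$ and $\hat\Omega=\Omega/\rho$. The curvature symmetries and $W\,\mathrm{Id}=0$ give
$$\operatorname{tr}\Omega=0,\quad \Omega p=0,\quad \partial_i\Omega_{ia}=0,\quad S_{ij}\partial_j\Omega_{ia}=-((WS)p)_a.\tag{5}$$
On $\mathrm{span}(e_0,e_1)$ we have $m\hat\Omega=e'\otimes e'$, where $e'=-\sqrt\eta\,e_0+\sqrt\xi\,e_1$. On the orthogonal complements of $e_0$ in $TM_0$ and of $e_1$ in $TM_1$, the tensor $m\hat\Omega$ acts by the scalars
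$$\eta-\tfrac{l}{k-1}\xi\qquad\text{and}\qquad\xi-\tfrac{k}{l-1}\eta.\tag{6}$$
Finally, define
$$q_1=\langle WS,S\rangle,\qquad q_2=\langle (WS)e,Se\rangle,\qquad q_3=\langle\hat\Omega,S^2\rangle,$$
$$q_4=q_2-\langle\hat\Omega,S\rangle S(e,e)+\hat\Omega(Se,Se).$$

**Lemma 4.** Fix $L>0$. Put $s=L/(L+\rho)$, $t=1-s$, $\psi=-\frac2\nu\frac{ds}{d\rho}$ and $\phi=s-\rho\psi$. The smooth field
$$V_L=\phi\,(WK)p+\psi\big(\langle\Omega,K\rangle p-\Omega Kp\big)$$
satisfies
$$\operatorname{Div}V_L=Q-(\nu-2t)s\langle\Omega,S\rangle+\frac sm\Big[\frac{l-2t\eta}{k-1}\mathrm{Ric}(p_0,p_0)+\frac{k-2t\xi}{l-1}\mathrm{Ric}(p_1,p_1)\Big],$$
where
$$Q=sq_1-\frac{2st}{\nu}\big(q_1+(m-2)q_2+q_3\big)+\frac{8st^2}{\nu}q_4 .$$

*Proof.* We evaluate the three terms of (2). By (5), $V_L$ is unchanged when $K$ is replaced by $S$. With primes denoting $d/d\rho$,
$$\partial_iV_L^i=\big(2\phi'+2\rho\psi'+(m+1)\psi\big)\langle\Omega,S\rangle=0 .$$
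So $\sigma$ drops out of the first term, which by (5) equals
$$\phi q_1+\rho(2\phi'+3\psi)q_2-\rho\psi q_3+2\rho^2\psi'(q_2-q_4).$$
This is $Q$, because $\rho s'=-st$ and $\rho^2s''=2st^2$.

The second term follows from $\langle p,V_L\rangle=s\langle\Omega,S\rangle$.

By (4) and the Ricci identity, the third term is
$$\tfrac\phi m\big[\tfrac l{k-1}\mathrm{Ric}(p_0,p_0)+\tfrac k{l-1}\mathrm{Ric}(p_1,p_1)\big]-\psi\langle\Omega,R(\cdot,p)p\rangle.$$
The Jacobi operator $R(\cdot,p)p$ is block diagonal, annihilates $e_0$ and $e_1$, and has block traces $\mathrm{Ric}(p_i,p_i)$. Substituting (6) gives the formula. ∎

Both Ricci coefficients in Lemma 4 are nonnegative, so lower Ricci bounds may be inserted.

## 4. Proof of Theorem 3 for $k=l=n$

Here $m=2n\ge4$. Replace $g$ by $g/2$. The hypotheses become $\mathrm{Ric}\ge m$ on $TM_0$ and $\mathrm{Ric}\ge m-2$ on $TM_1$. Up to a constant factor, the integrand $|S|^2+D(p,p)$ becomes $|S|^2+X-Y$. Choose
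$$L=\frac{3(m+4)\epsilon}{2\nu},\qquad h=\epsilon\,t\Big(1+\frac s2\Big),\qquad F=|S|^2+X-Y+\operatorname{Div}(V_L+2Z_h).$$
We prove
$$F\ge\epsilon^2t^2/12.\tag{7}$$

### Step 1. Reduction to four variables

For fixed $p\ne0$, $F$ is a quadratic polynomial in $S$. It is invariant under the group $O(n-1)\times O(n-1)$ fixing $e_0$ and $e_1$. So the invariant part of $S$ decouples from the orthogonal part $S''$, and $S''$ does not occur in the linear terms.

For $S''$ we have $A=B$ and $S''(e,e)=0$. Hence $|WS''|\le\epsilon|S''|$ and $q_1\ge-|S''|^2/m$. Since $\|\hat\Omega\|_{\rm op}\le\epsilon$, we also have $|q_i|\le\epsilon|S''|^2$ for $i\le3$, and $|q_4|\le2\epsilon|S''|^2$. Using $st\le\frac14$, $st^2\le\frac4{27}$ and $m\geq4$, the contribution of $S''$ is at least
$$\big(1-\tfrac14-\tfrac13-\tfrac{32}{81}\big)|S''|^2\ge0 .$$

We may therefore assume that $S$ is invariant. It is then determined by
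$$b=\tfrac12(A-B),\qquad \tau_i=T_i(e_i,e_i),\qquad c=S(e_0,e_1).$$
Write $|\tau|^2=\tau_0^2+\tau_1^2$, $u=\frac12(\tau_0-\tau_1)$, $z=\xi-\eta$, $r=2\sqrt{\xi\eta}$ and $\kappa=1-2\epsilon\geq0$. Note that $z^2+r^2=1$.

### Step 2. The quadratic part

From the definitions and (6),
$$\begin{aligned}|S|^2&=mb^2+m\epsilon|\tau|^2+2c^2,\qquad q_1=-mb^2+m\epsilon^2|\tau|^2-\tfrac2mc^2,\\
q_2&=\xi(b+\tau_0)(\epsilon\tau_0-b)+\eta(\tau_1-b)(\epsilon\tau_1+b)-\tfrac{c^2}m+\tfrac{\epsilon r}m c(\tau_0+\tau_1),\\
mq_3&=\eta(b+\tau_0)^2+\xi(\tau_1-b)^2+c^2-rc(\tau_0+\tau_1)\\&\quad+\big((n-1)\eta-n\xi\big)(b-2\epsilon\tau_0)^2+\big((n-1)\xi-n\eta\big)(b+2\epsilon\tau_1)^2,\\
q_4&=\tfrac\nu m\,r(b-2\epsilon u)\big(zc-r(b+u)\big).\end{aligned}$$
Hence
$$\begin{aligned}|S|^2+Q={}&t(m+4s)b^2+m\epsilon(1+\epsilon s)|\tau|^2+2\big(1-\tfrac{s^2}m\big)c^2\\&+2st\big[\kappa b(\xi\tau_0-\eta\tau_1)-\epsilon(\xi+2\epsilon\eta)\tau_0^2-\epsilon(\eta+2\epsilon\xi)\tau_1^2\big]\\&+\tfrac8mst^2\,r(b-2\epsilon u)\big(zc-r(b+u)\big).\end{aligned}$$
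We have $rzbc\ge-z^2b^2-\frac14r^2c^2$ and $2\epsilon(r^2u^2-rzuc)\ge-\frac14z^2c^2$. So
$$r(b-2\epsilon u)\big(zc-r(b+u)\big)\ge-b^2-\kappa r^2bu-\tfrac14c^2 .$$
The mixed terms in $b$ and $\tau_i$ now add up to
$$2\kappa st\,b\big[\xi(1-\tfrac8mt\eta)\tau_0-\eta(1-\tfrac8mt\xi)\tau_1\big]\ge-2\kappa st|b||\tau|\ge-4\kappa st^2b^2-\tfrac\kappa4|\tau|^2 .$$
Since $4\kappa+\frac8m\le4$, $\ 2\epsilon st+\frac\kappa4\le\frac14\le\frac14m\epsilon$, and $s^2+st^2\le1$, we obtain
$$|S|^2+Q\ge tPb^2+\tfrac34m\epsilon|\tau|^2+\tfrac32c^2,\qquad P:=m+4s^2.\tag{8}$$

### Step 3. The remaining terms

We have
$$s\rho=Lt,\qquad \rho h'=\tfrac\epsilon2st(1+2s),\qquad\rho^2h''=-\epsilon st^2(1+3s),$$
$$\langle\hat\Omega,S\rangle=-zb+\epsilon(\xi\tau_0+\eta\tau_1)-rc/m .$$
Put
$$\mu=\frac{3(m+4)(\nu-2t)}{2\nu},\qquad H=\frac4mst(1+3s),\qquad G=\frac{3(m+4)(m+4s)}{4\nu}.$$
By (3) and Lemma 4, the linear part of $F$ is $\epsilon t(\ell_bb+\ell_0\tau_0+\ell_1\tau_1+\ell_cc)$, where
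$$\begin{aligned}\ell_b&=m(1+\tfrac s2)+2s(1+2s)+\mu z-4H\xi\eta, &\ell_c&=r(Hz+\mu/m),\\ \ell_0&=\xi(s+2s^2-\epsilon\mu-2H\eta),&\ell_1&=-\eta(s+2s^2+\epsilon\mu-2H\xi).\end{aligned}$$
The part of $F$ independent of $S$ is at least
$$\rho z\big(1-(m-2)h-2\rho h'\big)+\epsilon Lt\big[m\xi+(m-2)\eta-\tfrac{8\nu}mt\xi\eta\big],$$
which equals $\epsilon^2t\big[3(m+4)\xi(1-\tfrac4mt\eta)-tGz\big]$.

Note that $\xi(1-\frac4mt\eta)\ge\xi^2+s\xi\eta$ and $z=\xi^2-\eta^2$. Completing squares with (8) gives $F\ge\epsilon^2t\,\Phi$, where
$$\Phi=3(m+4)(\xi^2+s\xi\eta)+tG(\eta^2-\xi^2)-\frac{\ell_b^2}{4P}-\frac{t(\ell_0^2+\ell_1^2)}{3m\epsilon}-\frac{t\ell_c^2}6 .$$

### Step 4. Positivity of $\Phi$

We have $0\le H\le st(1+3s)\le\min(\frac34,\frac43s)$. Since $\mu$ is affine in $s$, checking $s=0$ and $s=1$ gives
$$\tfrac32\le\epsilon\mu\le\tfrac94+\tfrac{15}4s,\qquad \mu/m\le2+s.$$
(At $s=0$, the bound $\epsilon\mu\le\frac94$ is equivalent to $(m-5)(m-6)\ge0$.) It follows that
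$$|\ell_0|\le5\xi,\qquad|\ell_1|\le\eta(s+2s^2+\epsilon\mu),\qquad \tfrac16\ell_c^2\le\tfrac23\xi\eta\big(2+\tfrac73s\big)^2\le\big(\tfrac83+10s\big)\xi\eta .$$
Also $\ell_b=\xi(\beta_+-4H\eta)-\eta t\beta_-$, where
$$\beta_+=3P-td,\qquad d=\tfrac m2+\tfrac{15}\nu-3-8s,\qquad\beta_-=\tfrac m2+3-\tfrac{15}\nu+4s .$$
For even $m\ge4$ we have $|d|\le m$, $\beta_+\ge4H$ and $0\le\beta_-\le\frac23m+4s$. Hence $\ell_b^2\le\xi^2\beta_+^2+\eta^2t^2\beta_-^2$. By Cauchy–Schwarz, $\beta_-^2\le4P(\frac m9+1)$. Therefore
$$\Phi\ge C_0\xi^2+tC_1\eta^2-\tfrac83t\,\xi\eta,$$
with
$$C_0=3(m+4)-tG-\frac{\beta_+^2}{4P}-\frac{25t}{3m\epsilon},\qquad C_1=G-t\Big(\frac m9+1\Big)-\frac{(s+2s^2+\epsilon\mu)^2}{3m\epsilon}.$$

Expanding $C_0$ gives
$$C_0=\tfrac34m+3+t\Big(\frac34-6s+\frac{75-60s}{4\nu}\Big)-\frac{t^2d^2}{4P}-\frac{25t}3\Big(1-\frac2m\Big).$$
Now use $s(\frac34m+3)\ge6st$ and $t^2d^2/(4P)\le mt/4$. This yields
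$$C_0\ge t\Big(\frac m2+\frac{245}{12m}-\frac{55}{12}\Big)\ge t\Big(\sqrt{245/6}-\frac{55}{12}\Big)\ge\frac32t .$$

The function $C_1$ is concave in $s$, so it suffices to check the endpoints.

- At $s=1$: $C_1=\frac{3(m+4)^2}{4\nu}-\frac{27}4m\epsilon\ge15-\frac{27}2=\frac32$, because $(m+4)^2-20\nu=(m-6)^2$.
- At $s=0$: $C_1\ge\frac34m+\frac{15}4-\frac m9-1-\frac{27}{16}>\frac32$.

Thus $\Phi\ge t\big(\frac32\xi^2+\frac32\eta^2-\frac83\xi\eta\big)\ge t/12$, which proves (7). ∎

This completes the proof of all the results for factors of equal dimension.

## 5. Proof of Theorem 3 for large $l$

We show that Theorem 3 holds for all $k\ge2$ and $l\ge l_0$, where $l_0$ is an absolute constant. All implied constants in this section are absolute. Rescale by
$$A=\epsilon a,\quad B=\epsilon b,\quad X=k\epsilon^2x,\quad Y=l\epsilon^2y,\quad T_1=\epsilon\sqrt l\,T,\quad N=\epsilon\sqrt{kl}\,\mathsf N.$$
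Let $\tau=T(e_1,e_1)$ and $\mathsf n=\langle\mathsf Ne_1,e_0\rangle$. In this section only, set
$$s=\frac2{2+y},\quad t=1-s,\quad j=s+s^2,\quad u=1-\frac j2,\quad f=\theta s^2y+u^2,\quad\theta=\frac{1+\epsilon}{1+2/l}.$$
A dot denotes $y\,d/dy$. Then $sy=2t$ and $\dot s=-st$. Choose
$$\mathcal V=\frac km\Big(\frac s{l-1}(W_1K)p_1-\frac jk(W_2K)p_1\Big)+\frac\epsilon m(lu\,p_0-kf\,p_1).$$
By (2), (3) and (4),
$$\begin{aligned}\frac{mF}{kl\epsilon^2}\ge{}&(a-b)^2+|T|^2+2m|\mathsf N|^2+x-y+s\Big(\frac{|T|^2}{l-1}-b^2+y\Big)\\&+\frac{2\dot s}l\Big(\frac{l|Te_1|^2-(l-2)\sqrt l\,b\tau}{l-1}-b^2\Big)+\epsilon(\nu s+2\dot s)y\Big(b-\frac{\sqrt l\,\tau}{l-1}\Big)\\&+j(ab-|\mathsf N|^2)+\frac{2\dot j}l\,a(b+\sqrt l\,\tau)-2\dot j|\mathsf Ne_1|^2-\epsilon(\nu j+2\dot j)(ay-\sqrt{xy}\,\mathsf n)\\&+ua-fb-\frac{2\dot f}l(b+\sqrt l\,\tau)+2\dot u\sqrt{x/y}\,\mathsf n-(u+2\epsilon\dot u)x+(f+2\epsilon\dot f)y .\end{aligned}$$
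The main part of the right side is $F_*+|T|^2+2m|\mathsf N|^2$, where
$$\begin{aligned}F_*&=(a-b)^2+x-y+s(y+yb-b^2)+ja(b-y)+u(a-x)-(s^2y+u^2)(b-y)\\&=\big(a-y-u(b-y)+\tfrac u2\big)^2+(t-u^2)(b-y)^2+t^2-\tfrac{u^2}4+(1-u)x .\end{aligned}$$
Here $u=\frac12t(2+s)\le\frac32t$, $\ t-u^2=\frac14ts^2(3+s)$, and $1-u=\frac12s(1+s)$. Since $sy=2t$, the main part is at least a positive absolute constant times
$$\mathcal N=(a-ub)^2+ts^2b^2+t^2+sx+|T|^2+m|\mathsf N|^2 .$$

The other terms fall into five groups.

1. **Terms quadratic in $a,b$.** They equal $\frac2lst\,b\big(b-(1+2s)a\big)$. Since $1-(1+2s)u=O(s)$, this is $O(l^{-1})\mathcal N$.

2. **Terms linear in $a,b$.** They equal $P_1a+P_2b$, where
$$P_1=-2\epsilon t\big(1+s-2t(1+2s)\big),\qquad P_2=2\epsilon t(1-2t)-2(\theta-1)st-2\dot f/l .$$
These are polynomials in $t$ with coefficients $O(l^{-1})$. The choice of $\theta$ makes $P_2$ divisible by $t^2$, and $P_2+uP_1$ vanishes at $s=0$. So $P_2+uP_1$ is divisible by $st^2$. Hence
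$$P_1a+P_2b=P_1(a-ub)+(P_2+uP_1)b=O(l^{-1})\mathcal N.$$

3. **Terms independent of $K$.** They equal $(\theta-1)s^2y^2+2\epsilon(\dot fy-\dot ux)=O(l^{-1})(t^2+sx)$.

4. **Terms containing $T$.** They are $O(l^{-1})|T|^2+O(l^{-1/2})|T|(st|a|+st|b|+t)$.

5. **Terms containing $\mathsf N$.** They are $O(|\mathsf N|^2+\sqrt{sx}\,|\mathsf N|)$.

Each group is $O(l^{-1/2})\mathcal N$. For $l\ge l_0$, therefore, $F$ is bounded below by a positive multiple of $\mathcal N$, and $\mathcal N>0$ when $p\ne0$. ∎

## 6. Proof of Theorem 3 for fixed $l$ and large $k$

Fix $l\ge2$. Constants in this section depend only on $l$. Let $\gamma=\gamma(l)>0$ be small, as determined in Step 2, and put $c=1-6\gamma$. Take $L=c\epsilon$, with $s,t$ as in Lemma 4. Define
$$x=t\xi,\qquad\delta=t\eta,\qquad y=sY/\epsilon^2=c\delta/\epsilon,\qquad\chi=\frac{1+\gamma t}{l+2},\qquad \chi_1=2\chi-\frac{\gamma s}{l+2}.$$
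Choose $\mathcal V=V_L+\epsilon Z_h$, where
$$h=1-s(1+\gamma t)+\theta s\chi y,\qquad\theta=\epsilon\big(\nu-(l+2)(1-\gamma)/c\big)=1+O(\epsilon).$$
Write $S=\epsilon(bD+S')$ with $S'\perp D$, and put
$$S'(e_1,e_1)=(l-1)\tau,\quad \mathsf n=S'(e_0,e_1),\quad R=b-(l-1)\tau,\quad\Sigma=\eta R-\sqrt{\xi\eta}\,\mathsf n .$$

Let $\mathcal N=tb^2+|S'|^2+x+y^2$, and call a term *negligible* if it is $O(\sqrt\epsilon)\mathcal N$. Since $t=x+\delta\le1$ and $\delta=O(\epsilon y)$, the following are negligible:
$$(\epsilon x+t\delta)|b|,\qquad(\epsilon x+\delta+\sqrt{x\delta})|S'|,\qquad\epsilon(x+ty+y^2),\qquad\delta(x+y).\tag{9}$$

### Step 1. Expansion of $F/\epsilon^2$

We work modulo negligible terms.

*Quadratic terms.* By Lemma 4 these are $\epsilon^{-2}(|S|^2+sq_1-2stq_2)$. In $q_2$ we may replace $D$ by $-\Pi_1$, and $WS$ by $\epsilon b\Pi_1+T_1/(l-1)$.

Let $w_1,w_0$ be the components of $S'e_1,S'e_0$ in $TM_1\cap e_1^\perp$. Then $q_2/\epsilon^2$ becomes
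$$-\Sigma(b+\tau)+\tfrac1{l-1}\big(\eta|w_1|^2+\sqrt{\xi\eta}\,\langle w_0,w_1\rangle\big).$$
Put $E=|S'|^2-l(l-1)\tau^2-2\mathsf n^2$, so that $E\ge2|w_0|^2+2|w_1|^2$. Since $2st\le\frac12$, the quadratic terms are at least
$$ltb^2+l(l-1+s)\tau^2+2\mathsf n^2+2st\Sigma(b+\tau)+\tfrac12E .$$

*Linear terms.* Lemma 4 contributes $clxb-y(b+\tau)$. We have
$$X\partial_Xs=-sx,\quad Y\partial_Ys=-s\delta,\quad X\partial_X(s\chi y)=-sxy\chi_1,\quad Y\partial_Y(s\chi y)=s\chi y-s\delta y\chi_1 .$$
So (3) contributes
$$lx(1-\gamma s)b+s\chi y\big((l+2)b-2(l-1)\tau\big)-2st\chi_1y\Sigma .$$
The errors in the coefficients of $S'$ are $O(\epsilon x+\delta+\sqrt{x\delta})$.

The error in the coefficient of $b$ is a polynomial in $x,\delta$ of bounded degree, with bounded coefficients and no constant term. Its monomials not containing $\delta$ have coefficients $O(\epsilon)$. The coefficient of the monomial $\delta$ is exactly
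$$\tfrac km\big[(l+2)(1-\gamma)+\theta c/\epsilon-\nu c\big]=0.$$
This error is therefore $O(\epsilon x+t\delta)$. By (9), all the linear errors are negligible.

*Terms independent of $S$.* The summand $1$ in $h$ cancels $D(p,p)$ exactly. The rest of $h$ is divisible by $s$, and $X\partial_X$, $Y\partial_Y$ preserve this divisibility. Since $X/\epsilon^2=cx/(s\epsilon)$ and $Y/\epsilon^2=y/s$, the last line of (3) contributes
$$cx(1+\gamma t)(l-y)+\chi y^2-\tfrac km(1+\gamma t)y .$$
The Ricci terms contribute at least $\frac{k-2x}m\,y$.

Adding the three parts gives $F/\epsilon^2\ge F_*+\frac12E$ modulo negligible terms. Here, with $\beta=1+c-\gamma s$,
$$F_*=F_2+x\big[l\beta b+cl(1+\gamma t)-(\gamma+c+c\gamma t)y\big],$$
$$\begin{aligned}F_2={}&ltb^2+l(l-1+s)\tau^2+2\mathsf n^2+2st\Sigma(b+\tau-\chi_1y)\\&-t(1-\gamma s)by-\big(1+2(l-1)s\chi\big)\tau y+\chi y^2 .\end{aligned}$$

### Step 2. Positivity

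Regard $F_2$ as a quadratic form in $(b,\tau,\mathsf n,y)$, with parameters $s,\eta,\gamma$. Let $F_2^0$ be its value at $\gamma=0$. Put $w=y/(l+2)$, $\omega=b+\tau$ and $\Theta=\omega-2w$. Then
$$\begin{aligned}F_2^0={}&t\big[R^2+\Theta^2+(l-2)(\omega^2-\omega w+w^2)\big]+2st\Sigma\Theta+2\mathsf n^2\\&+s\big[l^2\tau^2-3l\tau w+(l+2)w^2\big]\\ \ge{}& t(R+s\eta\Theta)^2+t(1-s^2\eta)\Theta^2+\mathsf n^2+s\big[l^2\tau^2-3l\tau w+4w^2\big].\end{aligned}$$
The last bracket is positive definite, and $R+s\eta\Theta=(1+s\eta)b+O(|\tau|+|w|)$. Set $\mathcal N_2=tb^2+\tau^2+\mathsf n^2+y^2$. For some $c_0>0$ we get
$$F_2^0\ge c_0s\,\mathcal N_2,\qquad F_2^0+ty^2\ge c_0\,\mathcal N_2 .$$
For $s\geq\frac12$, the second bound follows from the first after decreasing $c_0$. For $s\le\frac12$, its left side controls $R,\Theta,\mathsf n,w$, and hence also $b,\tau$.

Moreover $F_2=F_2^0+\frac\gamma{l+2}ty^2+O(\gamma s)\mathcal N_2$. So for small $\gamma$ we have $F_2\ge c_1\gamma\,\mathcal N_2$, with $c_1>0$.

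It remains to absorb the term $l\beta xb$. The terms of $F_2$ containing $b$ are
$$t(l+2s\eta)b^2+b\big[-t(1-\gamma s)y+O(\delta|\tau|+\delta y+\sqrt{x\delta}\,|\mathsf n|)\big].$$
Put $\hat b=b+\zeta$, where $\zeta=\dfrac{l\beta\xi}{2(l+2s\eta)}\in[0,\xi]$. Then $t(l+2s\eta)\zeta^2\le l\beta^2x/4$ and $t\zeta=\beta x/2+O(\delta)$. Modulo negligible terms,
$$F_*\ge F_2(\hat b,\tau,\mathsf n,y)+lx\Big[c(1+\gamma t)-\frac{\beta^2}4\Big]+xy\Big[\frac\beta2(1-\gamma s)-\gamma-c(1+\gamma t)\Big].$$
The two brackets equal $\gamma+O(\gamma^2)$ and $\gamma(1-\frac s2)+O(\gamma^2)$. Fix $\gamma$ so small that both exceed $\gamma/4$ and the bound on $F_2$ holds.

Since $tb^2\le2t\hat b^2+2x$, we conclude that
$$F/\epsilon^2\ge\big(c_2-O(\sqrt\epsilon)\big)\mathcal N$$
for some $c_2=c_2(l)>0$. Thus, for $k\ge k_0(l)$, we have $F>0$ whenever $p\ne0$.

Finally, take $m_*=l_0+\max_{2\le l\le l_0}k_0(l)$. If $k+l\ge m_*$, then either $l\ge l_0$ or $k\ge k_0(l)$. Together with Section 4, this proves Theorem 3. ∎
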